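\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\FF}{{\mathbb F}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\bG}{{\bf G}}
\newcommand{\bL}{{\bf L}}
\newcommand{\bS}{{\bf S}}
\newcommand{\bT}{{\bf T}}
\newcommand{\bB}{{\bf B}}
\newcommand{\bP}{{\bf P}}
\newcommand{\bU}{{\bf U}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\fe}{{\mathfrak e}}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Tr}{Tr}
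\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Deligne--Lusztig varieties and the McKay--Navarro conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\ell\geq 11$ be a prime. We prove the McKay--Navarro conjecture at $\ell$ for all finite groups. The main step is a uniform proof of the inductive McKay--Navarro condition for finite reductive groups at every non-defining prime $\ell\geq5$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite group with Sylow $\ell$-subgroup $P$, and let $\Irr_{\ell'}(G)$ be the set of its irreducible characters of degree prime to $\ell$. Let $\cH$ be the group of automorphisms of $\QQ^{\rm ab}$ which raise all roots of unity of order prime to $\ell$ to one and the same power $\ell^i$. The McKay--Navarro conjecture \cite{Na04,NSV} predicts an $\cH$-equivariant bijection
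$$\Irr_{\ell'}(G)\longrightarrow\Irr_{\ell'}(N_G(P)).$$
Our main result, Theorem \ref{MainThm}, is that \emph{this conjecture holds for every finite group when $\ell\geq 11$}.

Without the Galois action, this is the McKay conjecture, whose proof was completed by Cabanes and Sp\"ath \cite{CS}. Navarro, Sp\"ath and Vallejo \cite{NSV} reduced the Galois version to an inductive condition on simple groups, and Ruhstorfer and Schaeffer Fry \cite{RSF} settled the prime $2$. The inductive condition is known in defining characteristic \cite{Ru21,Jo1}, and for the Suzuki and Ree groups at odd primes \cite{Jo2}. For odd $\ell$, the chief obstacle has been the finite reductive groups in characteristic other than $\ell$. These have been approached by computing the Galois action through the Jordan decomposition of characters. Srinivasan and Vinroot did so for groups with connected center, first for complex conjugation \cite{SV15} and then in general \cite{SV20}. Their results were extended in \cite{SFTV}, and Ruhstorfer \cite{Ru26} has recently treated the inductive condition in type $C$.

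We compare the global and local Galois actions without computing either. Let $G=\bG^F$ with $\bG$ simple and simply connected, let $\ell\geq5$ be a non-defining prime, and let $N$ be the normalizer of the Sylow torus attached to $\ell$. We make $N$ act on the cohomology $H$ of a Deligne--Lusztig variety, compatibly with automorphisms, so that
$$\QQ_\ell N\cong\End_{\QQ_\ell G}(H).$$
This is Theorem \ref{EndThm}. The resulting correspondence of characters is defined over $\QQ_\ell$, so it commutes with $\cH$, and the rest of the inductive condition can be read off from $H$ (Theorem \ref{LieThm}). The Sylow $\ell$-subgroups need not be abelian.

Section \ref{Prelim} fixes notation. In Section \ref{Filt} we filter the Hecke category by the Euclidean lengths of braids, and in Section \ref{Mackey} we deduce a Mackey formula for complexes. In Section \ref{Endo} this formula shows that a pure braid group acts on $H$ trivially modulo $\ell$, which allows us to correct a braid action to an action of $N$. In Section \ref{Main} we verify the inductive condition for finite reductive groups and then for the remaining simple groups.

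Several ideas are borrowed. The braid action is due to Brou\'e and Michel \cite{BMi}, and to Digne and Michel \cite{DM14} for Levi subgroups. That $\End_G(H)$ should deform a group algebra, and that the cohomology groups should be disjoint, was conjectured in \cite{BM93,BMi}. Disjointness for roots of the full twist is the subject of recent work of Eteve \cite{Et26}; we need an integral statement for Levi subgroups, and prove it here. Section \ref{Filt} is modelled on the mutation of thimbles in Picard--Lefschetz theory \cite{Se08}, and Section \ref{Mackey} on categorical traces of Frobenius, as in \cite{Et24}. The correction in Section \ref{Endo} uses Galois-invariant paths, in the manner of Deligne and Drinfeld \cite{Dr90}, with a convergence estimate of the kind used by Litt \cite{Li18}.

\section{Preliminaries} \label{Prelim}

Until Section \ref{Main}, $\bG$ is a simple, simply connected group over $\overline\FF_p$, with a Frobenius morphism $F$ defining it over $\FF_q$, where $q=p^f$, and $G=\bG^F$. The prime $\ell\geq5$ divides $|G|$ and is different from $p$, and $k=\overline\FF_\ell$. Let $d$ be the order of $q$ modulo $\ell$, and let $\ell^m$ be the $\ell$-part of $q^d-1$. Put $\theta=2\pi/d$ if $d>1$ and $\theta=0$ if $d=1$, and let $\zeta=e^{i\theta}$. On the cocharacter group of an $F$-stable torus, $F$ acts as $q\phi$, with $\phi$ of finite order.

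Fix a Sylow $\Phi_d$-torus $\bS$ of $\bG$ \cite{BM92}. Put $\bL=C_\bG(\bS)$, $L=\bL^F$, and $N=N_G(\bS)=N_G(\bL)$. The Sylow $\ell$-subgroup $Z$ of $\bS^F$ is homocyclic of exponent $\ell^m$. Let $Z_1=\{z\in Z\mid z^\ell=1\}$.

\begin{lemma} \label{Sylow}
The group $Z$ is a Sylow $\ell$-subgroup of $L$, so that $\bL\neq\bG$. We have $C^\circ_\bG(Z_1)=\bL$, and $N/L$ acts faithfully on $Z_1$.
\end{lemma}
\begin{proof}
Let $\bT'$ be an $F$-stable maximal torus of $\bL$. As $\ell\geq5$, the $\ell$-part of its automorphism $\phi$ lies in the Weyl group, and indeed in that of $\bL$, since it fixes $X_*(\bS)$. So the $\ell'$-part of $\phi$ belongs to another maximal torus of $\bL$. By the maximality of $\bS$, the map $\phi$ has no eigenvalue of order $d\ell^i$ with $i>0$. Hence $(\bT'/\bS)^F$ is an $\ell'$-group, which proves the first claim.

Now take $\bT'$ with $\phi$ of order prime to $\ell$. Let $X$ be its character group, $\Phi$ the set of roots, and $\Phi'$ the set of roots trivial on $Z_1$. The group $Z_1$ is the $q^{-1}$-eigenspace of $\phi$ on the $\ell$-torsion of $\bT'$. Suppose that a root in $\Phi'$ is nontrivial on $\bS$. Then the dual eigenspace in $\ZZ\Phi'/\ell$ is nonzero and maps to zero in $X/\ell$. So $X/\ZZ\Phi'$ has a subgroup of order $\ell$ on which $\phi$ acts with order $d$. If $\ell$ is good, this subgroup embeds in $X/\ZZ\Phi$. It follows that $G$ is ${\rm SL}_n(q)$ with $d=1$, or ${\rm SU}_n(q)$ with $d=2$, or $E_8(q)$ with $\ell=5$. In these cases $\bS$ is a maximal torus. If $d\leq2$, then $\Phi'\subset\ell X$. If $d=4$ in type $E_8$, then $\Phi'\subset(2\pm\phi)X$, where nonzero vectors have squared length at least $10$. Both are impossible, so $C^\circ_\bG(Z_1)=\bL$.

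Finally, $N/L$ acts faithfully and $\QQ(\zeta)$-linearly on $X_*(\bS)\otimes\QQ$, hence faithfully on each eigenlattice of $\phi$ in $X_*(\bS)\otimes\ZZ_\ell$. Since $\ell$ is odd, it acts faithfully on their reductions, one of which is $Z_1$.
\end{proof}

Let $\fe$ be the $\zeta$-eigenspace of $\phi$ on $X_*(\bS)\otimes\CC$. Let $\fe^\circ$ be the complement in $\fe$ of the kernels of the roots $\alpha$ which are not roots of $\bL$. Call $u\in\fe^\circ$ \emph{generic} if $\re\alpha(u)\neq0$ for all these roots. The roots with $\re\alpha(u)>0$ then define the unipotent radical $\bU_u$ of a parabolic subgroup with Levi complement $\bL$, and $F(\bU_u)=\bU_{\zeta u}$. The group $G\times L$ acts on the Deligne--Lusztig variety
$$Y_u=\{g\bU_u\in\bG/\bU_u\mid g^{-1}F(g)\in\bU_uF(\bU_u)\}$$
by $(x,l)\cdot g\bU_u=xgl^{-1}\bU_u$. Its cohomology complexes are perfect over both $G$ and $L$. We embed $N$ in $Y_u$ by $n\mapsto n\bU_u$.

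\begin{lemma} \label{Fixed}
The fixed set of $Z_1\times1$ on $Y_u/(1\times Z)$ is $N/Z$. The fixed set of the diagonal copy of $Z_1$ on $Y_u$ is $L$.
\end{lemma}
\begin{proof}
If the image of $g\bU_u$ is fixed, then $g^{-1}Z_1g\subset Z\bU_u$. Changing $g$ within its coset, we may assume that $g^{-1}Z_1g=Z_1$. Then $g^{-1}F(g)$ centralizes $Z_1$. But $\bU_uF(\bU_u)$ is a product of root subgroups, on each of which $Z_1$ acts nontrivially. So $g\in G$, and $g\in N$ by Lemma \ref{Sylow}. The second claim follows, since $C_N(Z_1)=L$.
\end{proof}

We next recall the monodromic Hecke category. Fix an $F$-stable maximal torus and Borel subgroup $\bT\subset\bB$, with Weyl group $W$ and length function $l$. Choose $n_0$ prime to $p\ell$ and divisible by the $\ell'$-part of $|\bT'^F|$ for every $F$-stable maximal torus $\bT'$. Let $\tilde\bB\to\bB$ be the pullback of the isogeny $t\mapsto t^{n_0}$ of $\bT$. The stack $\cX=[\bG/\tilde\bB]$ is smooth and proper. Let
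$$\cD=D^b_\bG(\cX\times\cX,k).$$
This is monoidal under convolution, which we write as $(AA')(x,z)=\int_yA(x,y)\otimes A'(y,z)$, the integral denoting direct image with compact support. Let $\Delta_x$ and $\nabla_x$, for $x\in W$, be the standard and costandard objects, summed over all monodromies. Thus $\Delta_1$ is the unit, and $\Delta_x$ is a local system on the cell of $x$, placed in degree $-l(x)$ and extended by zero. We use the following standard facts. See \cite[Sec. 3]{LY}, and \cite{Et24,Sa25} for modular coefficients.
\begin{enumerate}
\item[(H1)] We have $\Delta_x\Delta_y\cong\Delta_{xy}$ when the lengths add, and $\nabla_x$ is inverse to $\Delta_{x^{-1}}$. Every object of $\cD$ has left and right duals.
\item[(H2)] The objects extended by zero from a union of cells form the thick subcategory generated by the corresponding $\Delta_x$. In particular, for a simple reflection $s$, the cone of $\Delta_s\to\nabla_s$ lies in the thick subcategory generated by the unit.
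\item[(H3)] We have $\Hom(\Delta_x,\Delta_y[i])=0=\Hom(\nabla_y,\nabla_x[i])$ unless $x\leq y$.
\end{enumerate}
For a set $I$ of simple roots, let $\cD_I$ be the thick subcategory generated by the $\Delta_x$ with $x\in W_I$. It is the Hecke category of the standard Levi subgroup attached to $I$. By (H1), sending the generator $\sigma_s$ to $\nabla_s$ attaches an invertible object to each element of the braid group $B_W$. We use the same symbol for a braid and its object.

Let $V=X_*(\bT)\otimes\CC$, with the Hermitian form $\langle\cdot,\cdot\rangle$, linear in the first variable, which extends a real inner product invariant under $W$ and $\phi$. Let $V^\circ$ be the complement of the root hyperplanes, so that $B_W=\pi_1(V^\circ/W)$. A path $\gamma$ in $V^\circ$ whose ends have regular real part has a class $[\gamma]\in B_W$. Each time $\re\gamma$ crosses a wall of type $s$, we record $\sigma_s$ if $\gamma$ passes the hyperplane anticlockwise, and $\sigma_s^{-1}$ otherwise. By joining every other point of $V^\circ/W$ to the base point once and for all, we define $[\gamma]$ for all paths. The class is multiplicative and invariant under $W$.

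\section{A filtration of the Hecke category} \label{Filt}

A \emph{stratum} of $V$ consists of the points which lie on a given set of root hyperplanes and on no others. For $v\in V$, choose a point of $V^\circ$ very near $v$. Let $B_v\subset B_W$ consist of the classes of the paths which join this point to one of its $W$-conjugates inside a small ball about $v$. If $\re v$ is dominant, and the same set $I$ of simple roots vanishes on $v$ and on $\re v$, we take $B_v$ to be the standard parabolic subgroup $B_I$.

Moving one end of all paths along a fixed path multiplies their classes by a fixed braid. We call this \emph{transport}. It is an autoequivalence of $\cD$, and we suppress it when comparing nearby points.

A \emph{route} from $a\in V^\circ$ to $Wv$ is a piecewise linear path from $a$ to some $xv$, which lies in $V^\circ$ except perhaps at its end. Diverting it just before the end, we obtain its \emph{classes}, which form a coset $\beta B_v$. Let $\cD_r(a,v)$ be the thick subcategory generated by the classes of all routes of length less than $r$. If $a$ moves in $V^\circ$ and $v$ moves in its stratum, through a total distance $\epsilon$, then transport maps $\cD_r$ into $\cD_{r+\epsilon}$.

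The segment $[a,xv]$ is a route unless $a$ lies on a \emph{wall} $\alpha(a)\in\RR_{<0}\,\alpha(xv)$. Suppose that $a$ crosses this wall at a point which lies on no wall of another root hyperplane. The classes of the segment on the two sides have the form $\beta\sigma_s\beta'$ and $\beta\sigma_s^{-1}\beta'$. Here $\beta\beta'$ is a class of the route which follows the segment until it is close to $\ker\alpha$, cuts the corner, and continues along the mirror image to $s_\alpha xv$. This route is shorter than the segment. So by (H2),
\begin{equation} \label{cross}
\text{crossing a wall does not change $[a,xv]$ modulo $\cD_{|a-xv|}(a,v)$.}
\end{equation}

\begin{lemma} \label{Morse}
If $a$ lies on no wall, then $\cD_r(a,v)$ is generated by the classes of the segments $[a,xv]$ of length less than $r$. Consequently, for $a\in V^\circ$ and $v$ in a fixed stratum, $\cD_r(a,v)$ is locally constant in $(r,a,v)$ as long as $r$ is none of the distances $|a-xv|$.
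\end{lemma}
\begin{proof}
Write $\cD'_r(a)$ for the subcategory generated by the segments. We use induction on the number of points of $Wv$ in the open ball of radius $r$ about $a$. Let $\gamma$ be a route of length less than $r$, parametrized by length. After a small perturbation, it crosses the walls transversally and for one root hyperplane at a time. We claim that the part of $\gamma$ after time $t$ lies in $\cD'_{r-t}(\gamma(t))$. This is clear on the last segment of $\gamma$.

As $t$ decreases, the balls of radius $r-t$ about $\gamma(t)$ increase. A generator $[\gamma(t),yv]$ remains a generator until $\gamma(t)$ crosses one of its walls. By \eqref{cross} it then changes by an object of $\cD_{r'}(\gamma(t),v)$, where $r'=|\gamma(t)-yv|$. The open ball of radius $r'$ about $\gamma(t)$ lies in the original ball and omits $yv$. So by induction this object lies in $\cD'_{r-t}(\gamma(t))$. This proves the claim, and $t=0$ gives the first statement. The second follows by transport to nearby points which lie on no wall.
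\end{proof}

Let $I$ and $J$ be proper sets of simple roots. Let $\cU$ be the set of pairs $(u,v)$ with $u$ in the stratum of $I$, $v$ in the stratum of $J$, and $|u|<|v|$. It is connected. For a double coset $\xi=W_IxW_J$, put
$$\omega_\xi=-\langle xv,u\rangle,\qquad\text{so that}\qquad|u-xv|^2=|u|^2+|v|^2+2\re\omega_\xi.$$
We call $\re\omega_\xi$ the \emph{height} of $\xi$. The double cosets of a given height form a \emph{level}, and those with a given value of $\omega_\xi$ form a \emph{cluster}. Let $\cD_{<\xi}=\cD_r(a,v)$, where $r$ is slightly less than $|u-xv|$ and $a\in V^\circ$ is sufficiently near $u$. By Lemma \ref{Morse}, this is stable under $B_u$ on the left as well as $B_v$ on the right.

\begin{lemma} \label{Segment}
The segments $[a,xv']$ which are routes, with $x\in\xi$, $a$ near $u$, and $v'$ near $v$ in its stratum, are all isomorphic in $\cD/\cD_{<\xi}$, up to multiplication by $B_u$ and $B_v$.
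\end{lemma}
\begin{proof}
By $W_I$-invariance we may fix $x$. Choose $u_1\neq u$ on the segment $[u,xv]$, close to $u$, and not equidistant from $xv$ and another point of $Wv$. Each of our segments passes through a point $a_1$ near $u_1$, and the part before $a_1$ contributes an element of $B_u$. So it is enough to compare the segments $[a_1,xv']$. By \eqref{cross}, these agree modulo the categories $\cD_{|a_1-xv'|}(a_1,v')$. By Lemma \ref{Morse} and the choice of $u_1$, such a category is unchanged when its radius is decreased by a fixed $\delta>0$. Its transport to $a$ therefore lies in $\cD_{<\xi}$.
\end{proof}

Let $b_\xi$ be one of these segments, and let $\cC_\xi$ be the thick subcategory of $\cD/\cD_{<\xi}$ generated by $B_ub_\xi B_v$. Let $\Sigma$ be a level at a point $\pi\in\cU$, with quotient category $\cQ=\cD/\cD_{<\xi}$. The two lemmas describe the situation at every nearby point $\pi'$. For $\xi\in\Sigma$, the quotient $\cD/\cD_{<\xi}$ at $\pi'$ is obtained from $\cQ$ by dividing by those $\cC_\eta$, $\eta\in\Sigma$, for which $\eta$ is lower than $\xi$ at $\pi'$. The object $b_\xi$ at $\pi'$ is the image of $b_\xi$ at $\pi$.

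\begin{thm} \label{SOD}
The following hold at every point of $\cU$.
\begin{enumerate}
\item[(i)] If $\xi\neq\eta$ have the same height and $\im\omega_\xi\geq\im\omega_\eta$, then $\Hom(\cC_\xi,\cC_\eta)=0$ in $\cD/\cD_{<\xi}$.
\item[(ii)] The functor $A\mapsto Ab_\xi$, from the thick subcategory generated by $B_u$ to $\cD/\cD_{<\xi}$, is fully faithful.
\end{enumerate}
\end{thm}
\begin{proof}
Passing to a Verdier quotient does not change $\Hom(A,A')$ if $A$ is left orthogonal, or $A'$ is right orthogonal, to the kernel. Say that a family of thick subcategories $\cC_\xi$ is \emph{ordered} by a real function $h$ if $\Hom(\cC_\xi,\cC_\eta)=0$ whenever $\xi\neq\eta$ and $h(\xi)\geq h(\eta)$. For such a family:
\begin{enumerate}
\item[(Q)] Dividing by some of its members does not change $\Hom(\cC_\xi,\cC_\eta)$ for the remaining members with $h(\xi)\geq h(\eta)$.
\end{enumerate}
Indeed, when we divide by one member $\cC_\nu$, either $h(\xi)\geq h(\nu)$ or $h(\nu)\geq h(\eta)$.

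Call a point \emph{good} if (i) holds there. By (Q), the good points form an open set, on which the truth of (ii) is locally constant. So it suffices to prove (i) everywhere and (ii) at one point.

\emph{Step 1: real points.} Let $u$ and $v_0$ be real and dominant, and let $v=e^{it}v_0$. Then $\omega_\xi=e^{it}h(\xi)$, where $h(\xi)=-\langle xv_0,u\rangle$ is strictly increasing for the Bruhat order on double cosets. For $0\leq t\leq\pi$ we may take $b_\xi=\Delta_x$, after transport along the arc from $v$ to $v_0$. This is because, for $0<t<\pi$, the segments from a real regular point meet no hyperplane, and for small $t$ all their crossings are clockwise. So $\cC_\xi$ is the image of the category of objects extended by zero from the cells in $\xi$. These categories are ordered by $h$, by (H3). Now (Q) gives (i) and (ii). For $-\pi\leq t\leq0$ the same argument applies with $\nabla_x$ and $-h$.

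\emph{Step 2: reversing an order.} Let $\Sigma=\Sigma'\sqcup\Sigma''$ be a level at any point of $\cU$, with quotient $\cQ$. Let $\pi_t$, $0\leq t\leq1$, be a path of good points near that point. Suppose that for $\xi\in\Sigma''$ and $\eta\in\Sigma'$, the number $\omega_\xi-\omega_\eta$ has positive real part at $\pi_0$, negative real part at $\pi_1$, and positive imaginary part whenever its real part vanishes. We claim that $\Hom_\cQ(\cC_\xi,\cC_\eta)=0$ for all such $\xi$ and $\eta$.

Let $\cC'$ be generated by the $\cC_\eta$ with $\eta\in\Sigma'$. Let $S(t)$ be the statement that, for each $\xi\in\Sigma''$, we have $\Hom(\cC_\xi,\cC')=0$ in the quotient $\cD/\cD_{<\xi}$ at $\pi_t$. Then $S(0)$ holds, because $\cC'$ is zero in these quotients.

Fix $t_0$ and a level $\Sigma_0\subset\Sigma$ at $\pi_{t_0}$, with quotient $\cQ_0$. For $t$ near $t_0$, the quotient attached to $\xi\in\Sigma_0\cap\Sigma''$ is obtained from $\cQ_0$ by dividing by the members of $\Sigma_0$ which are lower than $\xi$ at $\pi_t$. Since $\pi_{t_0}$ is good, dividing by those in $\Sigma'$ changes no morphisms out of the members of $\Sigma_0\cap\Sigma''$. Dividing further by those in $\Sigma''$ changes no morphisms into $\cC'$, provided that they are left orthogonal to $\cC'$ in $\cQ_0$. By induction on the height at $\pi_t$, the statements $S(t)$ and $S(t_0)$ are equivalent. So $S(1)$ holds. At $\pi_1$, no member of $\Sigma'$ is lower than a member of $\Sigma''$, and the same induction in $\cQ$ proves the claim.

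\emph{Step 3: general points.} Let $\cU_1$ be the set of $(u,v)$ such that $(u,e^{it}v)$ is good for all real $t$. It is open. Consider a point of its closure, and split one of its levels according to whether $\im\omega$ exceeds a given number. Step 2 applies to the path $(u',e^{it}v')$, $|t|\leq\epsilon$, where $(u',v')\in\cU_1$ is close enough to our point. So (i) holds there whenever $\im\omega_\xi>\im\omega_\eta$. That is, the clusters in a level form an ordered family.

Let $\cU_0$ be the set where $\omega_\xi=\omega_\eta$ only if this holds identically on $\cU$. It is dense and connected, as the $\omega_\xi$ are holomorphic in $(\bar u,v)$. On $\cU_0$ the clusters are constant. So at a point of $\cU_0$ in the closure of $\cU_1$, orthogonality within a cluster follows by (Q) from orthogonality at a nearby good point. Thus $\cU_1\cap\cU_0$ is open and closed in $\cU_0$. It is nonempty by Step 1, and hence $\cU_0\subset\cU_1$.

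\emph{Step 4: all points.} By Step 3, only orthogonality within a cluster remains. By (Q), we may rotate $v$ slightly and assume that the cluster is a whole level. Suppose that our point is $\pi_0$ on a complex line $\pi_\tau$, along which only $\bar u$ or only $v$ varies, and that $\pi_\tau$ is good for small $\tau\neq0$. Write $\omega_\xi(\pi_\tau)=\omega_\xi(\pi_0)+\tau c_\xi$. If $c_\xi\neq c_\eta$, choose a small $\tau_0$ with $\re\tau_0c_\xi>\re\tau_0c_\eta$, and split the level according to whether $\re\tau_0c$ exceeds $\re\tau_0c_\eta$. Step 2, applied to the half circle $\tau=e^{it}\tau_0$, gives $\Hom(\cC_\xi,\cC_\eta)=0$. If $c_\xi=c_\eta$, the same conclusion now follows from (Q) and the goodness of $\pi_\tau$.

Such a line exists, with $u$ varying, whenever $(u',v)\in\cU_0$ for some $u'$. So all these points are good. It then exists through every point, with $v$ varying.
\end{proof}

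\section{A Mackey formula for complexes} \label{Mackey}

Fix a generic $u\in\fe^\circ$. In this section we conjugate by an element of $\bG$ to reach the following standard form. The group $\bL$ is the standard Levi subgroup attached to a set $I$ of simple roots. Its Frobenius morphism is $\ad(\dot w)\circ F$, where $w\phi(I)=I$. We have $w\phi(u)=\zeta u$, the vector $\re u$ is dominant, and $B_u=B_I$. If $\bP=\bL\bU$ is the standard parabolic subgroup, then
$$Y=Y_u=\{g\bU\mid g^{-1}F(g)\in\bU\dot wF(\bU)\}$$
is smooth of dimension $l(w)$. The functor $R$ and its right adjoint ${}^*R$ are
$$R(M)=R\Gamma(Y,k)[l(w)]\otimes^{\mathbb L}_{kL}M,\qquad {}^*R(M)=R\Gamma_c(Y,k)[l(w)]\otimes^{\mathbb L}_{kG}M.$$

For $A\in\cD$, let $\Tr_G(A)=\int_xA(x,Fx)\in D^b(kG)$, and define $\Tr_L$ on $\cD_I$ in the same way. Put
$$A_0=\bigoplus_{z\in W_I}\nabla_z,\qquad M_0=\Tr_L(A_0).$$
Let $Y_\bL(z)$ be the Deligne--Lusztig variety of $\bL$ attached to $z$ and the Borel subgroup. By Lemma \ref{Sylow} and the choice of $n_0$, we have $\Tr_L(\nabla_z)=R\Gamma(Y_\bL(z)/Z,k)[l(z)]$. Since $L/Z$ is an $\ell'$-group, $M_0$ is a direct sum of shifts of simple $kL$-modules. Every simple module occurs, since every character occurs in a Deligne--Lusztig character. Also, $M_0$ is $N$-invariant, since automorphisms of $\bL$ commuting with Frobenius permute these varieties.

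Let $\Psi(A)=\nabla_wF(A)\nabla_w^{-1}$. This is a monoidal autoequivalence of $\cD$ which preserves $\cD_I$. So it commutes with the restriction functor $\rho:\cD\to\cD_I$, which is left adjoint to the inclusion.

\begin{lemma} \label{Basis}
There are objects $K_1,\dots,K_r$ of $\cD$, and thick subcategories $\cP_\xi$, for $\xi\in W_I\backslash W/W_I$, stable under $\cD_I$ on both sides, with the following properties.
\begin{enumerate}
\item[(i)] The functors $A\mapsto AK_i$ are fully faithful on $\cD_I$, their images generate $\cD$, and $\Hom(\cD_IK_i,\cD_IK_j)=0$ for $i>j$.
\item[(ii)] Each $K_i$ lies in one $\cP_\xi$, and $\cP_\xi$ is generated by the $\cD_IK_i$ which it contains.
\item[(iii)] The functor $\Psi$ permutes the $\cP_\xi$ and fixes exactly $|N:L|$ of them. A fixed one contains a single $K_i$, and then $\Psi(K_i)\cong K_i$ and $K_iA_0\cong A_0K_i$.
\end{enumerate}
\end{lemma}
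\begin{proof}
Take $J=I$ and $v=cu$, for a general complex number $c$ near $2$. Then each level is a single cluster, and no open segment $(u,xv)$ meets a root hyperplane which does not contain it. By Theorem \ref{SOD}(i), each graded piece of the filtration of $\cD$ by height is the orthogonal direct sum of its subcategories $\cC_\xi$.

Refine this filtration by moving $v$ to a general nearby point of $V^\circ$, so that the cosets $W_Ix$ have distinct heights. By Theorem \ref{SOD}(ii) for $J=\emptyset$, the $i$th graded piece is now the image of a fully faithful functor $A\mapsto Ab_i$ on $\cD_I$. By the condition on the open segments, $b_i\in B_Ib_\xi B_I$, where $\xi$ contains the $i$th coset.

We define $K_i$ inductively as the projection of $b_i$ to the left orthogonal of the $\cD_IK_j$ with $j<i$. This projection exists because $A\mapsto AK_j$ is fully faithful and has the left adjoint $A'\mapsto\rho(A'K_j^\vee)$, where $K_j^\vee$ is a dual of $K_j$. This proves (i). In particular, $\cD/\cD_{<\xi}$ is equivalent to the left orthogonal of $\cD_{<\xi}$, and we let $\cP_\xi$ correspond to $\cC_\xi$. Since the $\cP_\xi$ in one level are mutually orthogonal, (ii) follows.

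The unitary map $g=\zeta^{-1}w\phi$ fixes $u$ and $v$ and normalizes $W$. Push the arc $e^{it}u$, $0\leq t\leq\theta$, into $V^\circ$ by adding a small real dominant regular vector. It crosses each real wall at most once, anticlockwise, and ends in the chamber of $w$. So its class is $\nabla_w$, and the same holds for $v$. Rotating a path $\gamma$ from near $u$ to near $xv$ through the angle $\theta$, we find that $[g\gamma]\in B_I\Psi([\gamma])B_I$. Hence $\Psi$ preserves the filtration by height and maps $\cP_\xi$ to $\cP_{g\xi g^{-1}}$.

Suppose that $\xi$ is fixed, and let $x$ be its shortest element. Then $yw\phi(xv)=\zeta xv$ for some $y\in W_I$. As $\bS$ is a Sylow $\Phi_d$-torus, the $\zeta$-eigenspace of $yw\phi$ is $\fe$. So $W_I$ fixes $xv$. It follows that $\xi=W_Ix$, that $x(I)=I$, and that $x$ commutes with $w\phi$. Conversely, each such $x$ gives a fixed $\xi$, and these elements form a group isomorphic to $N/L$.

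For such $x$, the segment $[u,xv]$ lies in the stratum of $I$. Let $b$ be its class after it is pushed into $V^\circ$ as above. Sliding a small loop along the segment gives $b\nabla_z\cong\nabla_{xzx^{-1}}b$ for $z\in W_I$, and rotating the segment gives $\Psi(b)\cong b$. Projection to the left orthogonal of $\cD_{<\xi}$ commutes with $\Psi$ and with multiplication by $B_I$, so (iii) follows.
\end{proof}

By (i), every $A\in\cD$ is an iterated extension, in a fixed order, of objects $A_iK_i$. The \emph{coordinates} $A_i\in\cD_I$ are unique.

\begin{lemma} \label{Trace}
There are $K_i'\in\cD$ such that, for all $A\in\cD$, the $i$th coordinate of $A$ is $\rho(AK'_i)$, and ${}^*R\Tr_G(A\nabla_w)$ is an iterated extension of the complexes $\Tr_L\rho(K_iA\Psi(K'_i))$.
\end{lemma}
\begin{proof}
Let $\cK$ be the derived category of sheaves on $\cX\times\cX$ which are equivariant for $\bP\times_\bL\bP$. It is a right $\cD$-module under convolution. Let $\cX_I=[\bP/\tilde\bB]$, on which $\bU$ acts trivially. Restriction to $\cX\times\cX_I$, followed by extension by zero, identifies $\cD$ with the objects of $\cK$ supported there. Call this functor $j$. By adjunction,
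\begin{align*}
\Hom_\cK(j(A)K_i,j(A')K_h)&=\Hom_\cD(A\rho(K_iK_h^\vee),A')&&(A,A'\in\cD),\\
\Hom_\cD(AK_i,A'K_h)&=\Hom_{\cD_I}(A\rho(K_iK_h^\vee),A')&&(A,A'\in\cD_I).
\end{align*}
The second formula and Lemma \ref{Basis}(i) show that $\rho(K_iK_h^\vee)$ is zero for $i>h$, and maps isomorphically to the unit for $i=h$. So the functors $A\mapsto j(A)K_i$ are fully faithful, with semiorthogonal images. These images generate $\cK$. Indeed, if $x$ is shortest in $W_Ix$, then the $\bP$-orbit of $x$ in $\cX$ is fibered over $\cX_I$ in $\bU$-orbits, so an object extended by zero from $\cX$ times this orbit has the form $j(A)\Delta_x$. Moreover, $\Delta_x$ is an extension of objects of the $\cD_IK_i$.

Let $\delta\in\cK$ be the direct image with compact support of $k[2\dim\bU]$ under the map $\bU\times\cX\to\cX\times\cX$, $(h,x)\mapsto(hx,x)$. By the above, $\delta$ is an iterated extension of objects $j(K'_i)K_i$. This defines the $K'_i$.

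Regard $A\in\cD$ as a $\bP$-equivariant complex on $\cX_I\times\cX$. Its convolution with $\delta$ is $A$, and its convolution with $j(K_i')K_i$ is $\rho(AK_i')K_i$. This proves the first claim.

For $A'\in\cD$, define a triangulated functor $\tau:\cK\to D^b(kL)$ by
$$\tau(Q)=\int_{x,y}Q(y,x)\otimes A'(x,\dot wFy)[-l(w)].$$
The variety $\tilde Y=\{g\in\bG\mid g^{-1}F(g)\in\dot wF(\bU)\}$ is an affine bundle over $Y$ of rank $\dim\bU-l(w)$. The map $(g,x)\mapsto(g^{-1}F(g),g^{-1}x)$ identifies $G\backslash(\tilde Y\times\cX)$ with $\dot wF(\bU)\times\cX$. Hence $\tau(\delta)={}^*R\Tr_G(A')$. On the other hand, changing the order of integration gives
$$\tau(j(K'_i)K_i)=\int_{a\in\cX_I}(K_iA'F(K'_i))(a,\dot wFa)[-l(w)]=\Tr_L\rho\big(K_iA'F(K'_i)\nabla_w^{-1}\big).$$
For the last equality, note that at a point of $\cX_I\times\cX_I$, convolution with $\nabla_w^{-1}=\Delta_{w^{-1}}$ is integration over a single $\bU$-orbit. This orbit is an affine space of dimension $l(w)$, on which the integrand is constant. Taking $A'=A\nabla_w$ completes the proof.
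\end{proof}

\begin{prop} \label{MackeyProp}
The complex ${}^*R\,R(M_0)$ is an iterated extension of $|N:L|$ copies of $M_0$.
\end{prop}
\begin{proof}
The locus of $x\in\cX$ for which $(x,Fx)$ has relative position in $W_Iw$ is $Y\times^L\cX_I$. So for $A\in\cD_I$ we have $\Tr_G(A\Delta_w)=R\Gamma_c(Y,k)[l(w)]\otimes^{\mathbb L}_{kL}\Tr_L(A)$. Since the Lang map is smooth and $\cX$ is proper, Verdier duality gives $R(M_0)=\Tr_G(A_0\nabla_w)$.

Now apply Lemma \ref{Trace}. The object $\rho(K_iA_0\Psi(K'_i))$ is the image under $\Psi$ of the $i$th coordinate of $\Psi^{-1}(K_iA_0)$. If $K_i\in\cP_\xi$, then $K_iA_0\in\cP_\xi$. By Lemma \ref{Basis}, this object is zero if $\Psi$ moves $\cP_\xi$, and it is $A_0$ otherwise.
\end{proof}

\section{The action of the normalizer on cohomology} \label{Endo}

Consider the group of automorphisms of the abstract group $\bG$ generated by the bijective isogenies. The centralizer of $F$ in this group maps onto $\Aut(G)$, with kernel $\langle F\rangle$, whenever $G$ is quasi-simple \cite[Sec. 2.5]{GLS}. We assume from now on that it is. Let $\cA$ be the stabilizer of $\bS$ in this centralizer. An element $a\in\cA$ acts on $X_*(\bS)\otimes\RR$ as $q^{\nu(a)}\bar a$, where $\bar a$ has finite order, and $\nu:\cA\to\frac1{2f}\ZZ$ is a homomorphism with $\nu(F)=1$. The group
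$$\mathbb G=(G\times N)\rtimes\cA$$
acts on $\fe^\circ$ through a finite group, with $G$ acting trivially. It also acts on the family of varieties $Y_u$, up to universal homeomorphisms. Namely, $a$ maps $Y_u$ to $Y_{\bar au}$, and $n\in N$ maps $g\bU_u$ to $gn^{-1}\bU_{nu}$. The elements $((n,n),\ad(n)^{-1})$ act trivially.

We first make the complexes $C_u=R\Gamma(Y_u,\ZZ_\ell)\in D^b(\ZZ_\ell[G\times L])$ into a $\mathbb G$-equivariant local system on $\fe^\circ$. A path $\gamma$ between generic points will then give an isomorphism $\gamma_*$.

Let $d>1$. For $u\in\fe^\circ$ with $e^{it}u$ generic, write $\bU_t$ and $Y_t$ for the group and the variety attached to $e^{it}u$. Let $t\leq t'\leq t+\theta$. Since $\theta\leq\pi$, we have
$$\bU_t\cap\bU_{t+\theta}\subset\bU_{t'}=(\bU_{t'}\cap\bU_t)(\bU_{t'}\cap\bU_{t+\theta}).$$
A point of $Y_t$ has a representative $g$ with $g^{-1}F(g)\in\bU_{t+\theta}$, unique modulo $\bU_t\cap\bU_{t+\theta}$. Sending it to $g\bU_{t'}$ defines a morphism $D_{t',t}:Y_t\to Y_{t'}$. The corresponding representative of the image is $gh$, for some $h\in\bU_{t'}\cap\bU_{t+\theta}$. It follows that $D_{t'',t'}D_{t',t}=D_{t'',t}$ for $t'\leq t''\leq t+\theta$. Also $D_{t+\theta,t}=F$, so these maps are universal homeomorphisms. They are locally constant in $u$. We take them as transition functions for the cover of $\fe^\circ$ by the open sets on which $e^{it}u$ is generic, for $0\leq t\leq\theta$. They are the identity on the subset $N$.

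Let $d=1$. Then $Y_u=G/\bU_u^F$, and we use the Radon transforms, which send $g\bU_u^F$ to the sum of the cosets of $\bU_{u'}^F$ which meet it. They are invertible over $\ZZ_\ell$ \cite{HL} and compose along minimal galleries. So they define a local system, by Deligne's presentation of the fundamental groupoid \cite{De72}. Their matrices restrict to the identity on $N\times N$.

In both cases, $F\in\cA$ acts as $\gamma_*$ for the path $e^{it}u$, $0\leq t\leq\theta$.

Fix a generic $u$, and put $Y=Y_u$, $C=C_u$, and $E=\End_{D^b(\ZZ_\ell G)}(C)$. For $n$ in a set of representatives of $N/L$, let $\tilde n\in E$ be the action of $n$ followed by $\gamma_*$, for some path $\gamma$ from $nu$ to $u$. We take $\tilde1=1$. Then $\tilde nl\tilde n^{-1}=nln^{-1}$ for $l\in L$.

We will use the localization theorem in equivariant cohomology. Let $\Lambda$ be $k$ or $\ZZ/\ell^m$. For a complex $M$ of $\Lambda Z$-modules, let $\Loc(M)$ be obtained from $H^*(Z,M)$ by inverting the Chern classes of all characters of $Z$ of order $\ell^m$. As $Z$ is homocyclic, $H^*(Z,\Lambda)$ is the tensor product of an exterior algebra and a polynomial algebra over $\Lambda$, in which these classes are primitive linear forms. So $\Loc(\Lambda)$ is faithfully flat over $\Lambda$. A subgroup which does not contain $Z_1$ lies in the kernel of such a character. Hence $\Loc$ kills the complexes induced from such subgroups, and it does not distinguish the cohomology of a $Z$-variety from that of the fixed set of $Z_1$. By Lemma \ref{Fixed}, we get
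\begin{equation} \label{loc}
\Loc R\Gamma(Y/Z,\Lambda)=\Lambda[N/Z]\otimes\Loc(\Lambda),\qquad\Loc R\Gamma(Y,\Lambda)=\Lambda L\otimes\Loc(\Lambda),
\end{equation}
for the left and the diagonal action of $Z$, respectively. By construction, every $\gamma_*$ induces the identity on the right hand sides.

\begin{prop} \label{Free}
We have $\Hom_{D^b(\ZZ_\ell G)}(C,C[i])=0$ for $i\neq0$, and $E$ is a free $\ZZ_\ell L$-module with basis $\{\tilde n\}$.
\end{prop}
\begin{proof}
For a simple $kL$-module $\lambda$, with projective cover $P_\lambda$, let $h_\lambda(t)$ be the Poincar\'e polynomial of its multiplicity in $M_0$. This is nonzero and depends only on the $N$-orbit of $\lambda$. Let $r_{\lambda\lambda'}(t)$ be the Poincar\'e polynomial of $\RHom(RP_\lambda,R\lambda')$. By Proposition \ref{MackeyProp}, we have, coefficient by coefficient,
\begin{equation} \label{bound}
\sum_{\lambda'}r_{\lambda\lambda'}(t)h_{\lambda'}(t)\leq|N:L|\,h_\lambda(t).
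\end{equation}
If $\lambda$ and $\lambda'$ are conjugate, comparing the highest and lowest degrees shows that $r_{\lambda\lambda'}$ is constant.

Put $\bar C=C\otimes^{\mathbb L}_{\ZZ_\ell Z}k\cong R\Gamma(Y/Z,k)$. Let $e$ be the sum of an $N$-orbit of block idempotents of $kL$. By what we have shown, $\RHom_G(e(C\otimes k),e\bar C)$ is concentrated in degree $0$, and its dimension is at most that of $k[N/Z]e$. By the first of these facts, $\End_G(e\bar C)$ is the space of $Z$-invariants in $\Hom_G(e(C\otimes k),e\bar C)$.

Now consider the linear map $k[N/Z]e\to\End_G(e\bar C)$ given by $ln\mapsto l\tilde n$. It is injective, because by \eqref{loc} it induces the regular action on $\Loc(e\bar C)$. So $k[N/Z]e\to\Hom_G(e(C\otimes k),e\bar C)$ is bijective. The conjugates of $\lambda$ therefore already give equality in \eqref{bound}, and all other $r_{\lambda\lambda'}$ vanish.

Thus $\RHom_G(C,C)\otimes^{\mathbb L}_{\ZZ_\ell Z}k$ is concentrated in degree $0$, with basis the $l\tilde n$, for $l\in L/Z$. Nakayama's lemma over the local ring $\ZZ_\ell Z$ gives the result.
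\end{proof}

Let $H=\bigoplus_iH^i(Y,\QQ_\ell)$. By the proposition, $E\otimes\QQ=\End_{\QQ_\ell G}(H)$. Let $\mathfrak O$ be the maximal order of $\QQ_\ell Z$. Since each $\tilde n$ normalizes $\mathfrak O$, the lattice $E'=\mathfrak OE$ is an order in $E\otimes\QQ$.

\begin{prop} \label{Congruence}
For every loop $\gamma$ at $u$, we have $\gamma_*\in1+\ell^mE'$.
\end{prop}
\begin{proof}
Write $\gamma_*=\sum_na_n\tilde n$, with $a_n\in\ZZ_\ell L$. Since $\gamma_*$ commutes with $Z$, so does each term. Under conjugation by $Z$, the lattice $\ZZ_\ell L\tilde n$ is a permutation module, with all stabilizers equal to $C_Z(n)$. So $a_n\tilde n$ is a relative trace from $C_Z(n)$ to $Z$, and it is divisible by the sum of the elements of $[Z,n]$. If $n\neq1$, then $C_Z(n)$ does not contain $Z_1$, by Lemma \ref{Sylow}. Hence $\ell^m$ divides the order of $[Z,n]$, and $a_n\tilde n\in\ell^mE'$.

By Proposition \ref{Free}, $E^Z$ is the endomorphism ring of $C$ in $D^b(\ZZ_\ell[G\times Z])$. So it acts on the second module in \eqref{loc}, with $\Lambda=\ZZ/\ell^m$. The terms with $n\neq1$ act as zero, since they factor through complexes induced from $C_Z(n)$. The element $\gamma_*$ acts as the identity. Therefore $a_1\equiv1\pmod{\ell^m}$.
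\end{proof}

The variety $\fe^\circ$, its hyperplanes, and the action of $\mathbb G$ on it are defined over $\mathbb K=\QQ(\zeta,\sqrt p)$. Choose the generic point $u$ to be $\mathbb K$-rational. Its orbit $O$ is a finite set of generic $\mathbb K$-rational points. For $x\in O$, write $H_x$ and $E'_x$ for the analogues of $H$ and $E'$.

\begin{lemma} \label{Path}
There are isomorphisms $c_{xy}:H_y\to H_x$, for $x,y\in O$, which are permuted by $\mathbb G$ and satisfy $c_{xy}c_{yz}=c_{xz}$, such that $c_{xy}\in(1+\ell^mE'_x)\gamma_*$ for every path $\gamma$ from $y$ to $x$.
\end{lemma}
\begin{proof}
Let $M=M_{xy}$ be the completed $\ZZ_\ell$-span of the set of pro-$\ell$ paths from $y$ to $x$. Filter it by the submodules $M^i$ given by the powers of the augmentation ideal. By Proposition \ref{Congruence}, $\gamma\mapsto\gamma_*$ extends to $M$, and it maps $M^i$ into $\ell^{mi}E'_x\gamma_*$.

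The absolute Galois group of $\mathbb K$ acts on the modules $M_{xy}$, compatibly with composition and with $\mathbb G$. Since $\mathbb K$ is unramified at $\ell$, there is an element $\sigma$ whose cyclotomic character $r$ is a topological generator of $\ZZ_\ell^\times$. The group $H_1(\fe^\circ,\ZZ_\ell)$ is spanned by loops around the hyperplanes, so $\sigma$ acts on it by $r$. Hence $\sigma$ acts on $M^i/M^{i+1}$ by $r^i$. Put
$$D_n=\prod_{i=1}^n(1-r^i),\qquad c^{(n)}=D_n^{-1}\prod_{i=1}^n(\sigma-r^i)\,\gamma\in M\otimes\QQ.$$
Then $D_1$ is a unit, and $v_\ell(D_n)\leq n\ell/(\ell-1)^2\leq5n/16$. We have
$$c^{(n)}-c^{(n-1)}=D_n^{-1}\prod_{i=0}^{n-1}(\sigma-r^i)\,\gamma\in D_n^{-1}M^n.$$
So $c^{(n)}_*$ converges to an element $c_{xy}\in(1+\ell^mE'_x)\gamma_*$. Changing $\gamma$ changes $c^{(n)}$ by an element of $D_n^{-1}M^{n+1}$. The limit is therefore independent of $\gamma$, and so it is compatible with $\mathbb G$.

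Finally, let $\epsilon=D_n^2(c^{(n)}_{xy}c^{(n)}_{yz}-c^{(n)}_{xz})$. Then $\epsilon\in M^1$ and $\sigma\epsilon\equiv\epsilon$ modulo $M^{n+1}$. Hence $D_n\epsilon\equiv\prod_{i=1}^n(\sigma-r^i)\epsilon\equiv0$ modulo $M^{n+1}$. Since $v_\ell(D_n^3)\leq15n/16$, we obtain $c_{xy}c_{yz}=c_{xz}$ in the limit.
\end{proof}

\begin{thm} \label{EndThm}
The action of $G\times L$ on $H$ extends to an action of $(G\times N)\rtimes(\cA/\langle F\rangle)$, in which the elements $((n,n),\ad(n)^{-1})$ act trivially, and which induces an isomorphism $\QQ_\ell N\cong\End_{\QQ_\ell G}(H)$.
\end{thm}
\begin{proof}
Let $g\in\mathbb G$ act on $H=H_u$ by $s(g)=c_{u,gu}\circ g$. By Lemma \ref{Path}, this is an action, and $s(n)\in(1+\ell^mE')\tilde n$. The $\tilde n$ form a basis of $E'$ over $\mathfrak O\cdot\ZZ_\ell L$, and hence so do the $s(n)$. This gives the isomorphism.

It remains to make $F$ act trivially. The element $F$ is central in $\mathbb G$. It acts on the family as $\gamma_*$ for a path $\gamma$, so $s(F)\in1+\ell^mE'$. If $\ell^j$ divides $f$, then $p^{df/\ell^j}\equiv1\pmod\ell$, and so $m\geq j+1$. Therefore $\nu(g)\log s(F)\in\ell E'$ for all $g\in\mathbb G$, where $\nu$ is extended by zero on $G\times N$. The required action is $g\mapsto s(g)\exp(-\nu(g)\log s(F))$.
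\end{proof}

\section{Proof of the main theorem} \label{Main}

We recall the inductive condition of \cite[Definition 3.1]{NSV}. Let $X$ be the universal covering group of a nonabelian simple group of order divisible by $\ell$. Let $P$ be a Sylow $\ell$-subgroup of $X$, and let $\Gamma$ be its stabilizer in $\Aut(X)$. The condition asks for a proper $\Gamma$-stable subgroup $N\geq N_X(P)$ and a $\Gamma\times\cH$-equivariant bijection $\Omega:\Irr_{\ell'}(X)\to\Irr_{\ell'}(N)$. For each $\chi$, there must also be projective representations $\mathcal R$ of $X\rtimes\Gamma_\chi$ and $\mathcal R'$ of $N\rtimes\Gamma_\chi$ over $\QQ^{\rm ab}$, associated with $\chi$ and $\Omega(\chi)$, such that:
\begin{enumerate}
\item their factor sets agree and take roots of unity as values;
\item they give the same scalars on the centralizer of $X$;
\item for $a\in(\Gamma\times\cH)_\chi$, the functions $\mu_a$ and $\mu'_a$ on $\Gamma_\chi$ defined by $\mathcal R^a\sim\mu_a\mathcal R$ and $\mathcal R'^a\sim\mu'_a\mathcal R'$ agree.
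\end{enumerate}
By \cite[Theorem A]{NSV}, if this holds for all such $X$, then the McKay--Navarro conjecture holds at $\ell$ for all finite groups.

Fix an embedding of $\QQ^{\rm ab}$ in $\overline\QQ_\ell$, so that $\cH$ fixes every character with values in $\QQ_\ell$. Given $N$ as above, let $\Theta$ be the quotient of $(X\times N)\rtimes\Gamma$ by the elements $((n,n),\ad(n)^{-1})$, for $n\in N_X(P)$. The image of $X\times N$ is normal in $\Theta$, with quotient $\Out(X)$.

\begin{lemma} \label{Criterion}
Suppose that $\Theta$ has a $\QQ_\ell$-valued virtual character $\mu$ whose restriction to $X\times N$ is $\sum_\chi\pm\chi\otimes\overline{\Omega(\chi)}$, for a bijection $\Omega:\Irr_{\ell'}(X)\to\Irr_{\ell'}(N)$. Then the inductive condition holds.
\end{lemma}
\begin{proof}
The restriction is invariant under $\Gamma\times\cH$, so $\Omega$ is equivariant. Fix $\chi$, and let $\mathcal V$ be a projective representation of $\Theta_\chi$ associated with $\chi\otimes\overline{\Omega(\chi)}$. The part of $\mu|_{\Theta_\chi}$ lying over this character is $\pm\mathcal V\otimes(M_+-M_-)$. Here $M_\pm$ are projective representations of $\Out(X)_\chi$ with the inverse factor set, and $\dim M_+-\dim M_-=1$. So $\tau=\mathcal V\otimes\det M_+\otimes(\det M_-)^{-1}$ is an ordinary representation extending $\chi\otimes\overline{\Omega(\chi)}$. It depends only on $\mu$ and $\chi$, and hence it is invariant under $(\Gamma\times\cH)_\chi$.

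Choose $\mathcal R$ with a factor set of finite order, and define $\mathcal R'$ by letting $\tau((x,n),g)$ be the tensor product of $\mathcal R(xg)$ and the contragredient of $\mathcal R'(ng)$. Then (1) holds. Both lift to representations of finite groups, so they can be realized over $\QQ^{\rm ab}$. Property (2) holds by the definition of $\Theta$. Finally, $\tau\cong\tau^a\cong(\mu_a/\mu'_a)\tau$, which gives (3) by Gallagher's theorem.
\end{proof}

\begin{thm} \label{LieThm}
Let $\bG$ be simple and simply connected in characteristic $p$, with a Frobenius morphism $F$, and suppose that $X=\bG^F$ is the universal covering group of a nonabelian simple group. Then the inductive McKay--Navarro condition holds for $X$ at every prime $\ell\geq5$ with $\ell\neq p$.
\end{thm}
\begin{proof}
Use the notation of Section \ref{Prelim}, with $G=X$. By \cite[Theorem 5.14]{Ma07}, we may choose $P$ with $N_G(P)\leq N$. The group $N$ is proper, as it normalizes the noncentral subgroup $Z$. Since Sylow $\Phi_d$-tori are conjugate, the Frattini argument shows that $\Gamma\leq\cA/\langle F\rangle$.

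By Theorem \ref{EndThm}, the character of $G\times N$ on $H$ is $\sum_{\psi\in\Irr(N)}\chi_\psi\otimes\bar\psi$, where the $\chi_\psi$ are distinct irreducible characters, each occurring in a single degree. So the Lusztig restriction ${}^*R_\bL^\bG\chi$ of $\chi\in\Irr(G)$ has degree $\pm\psi(1)$ if $\chi=\chi_\psi$, and it is zero for all other $\chi$.

If $z\in Z$ and $\bG_1=C^\circ_\bG(z)$, then ${}^*R_\bL^\bG\chi$ and ${}^*R_\bL^{\bG_1}(\chi|_{\bG_1^F})$ agree at $z$, by \cite[Corollary 12.5]{DM91}. So their degrees are congruent modulo $\ell$. Repeating this for a set of generators of $Z$, and using Lemma \ref{Sylow}, we find that ${}^*R_\bL^\bG\chi(1)\equiv\chi(1)\pmod\ell$. Hence $\psi\mapsto\chi_\psi$ restricts to a bijection $\Irr_{\ell'}(N)\to\Irr_{\ell'}(G)$. The sum of the corresponding isotypic components of $H$ is a $\QQ_\ell\Theta$-module, and Lemma \ref{Criterion} applies.
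\end{proof}

We turn to the other simple groups. The next lemma is an equivariant form of a construction of Rouquier \cite{Ro95}.

\begin{lemma} \label{Cyclic}
The inductive condition holds if $|P|=\ell$ and $\ell$ does not divide $|\Out(X)|$.
\end{lemma}
\begin{proof}
Let $N=N_X(P)$, and let $\mathcal O$ be the ring of integers of a large Galois extension of $\QQ_\ell$. The group $\Theta$ acts on the set $X$. Let $M$ be the non-projective part of the permutation module $\mathcal OX$, and let $Q$ be its projective cover. Since $\Out(X)$ is an $\ell'$-group, both constructions commute with restriction to $X\times N$.

Consider a block of $X$ with defect group $P$. We use the theory of cyclic blocks, as in \cite{Ro95}. The module $M$ induces a stable equivalence with the Brauer correspondent. The characters $\psi$ of the latter with $P$ in their kernel correspond bijectively to the edges $S$ of the Brauer tree. Here $M\otimes_N\psi$ is the character of the positive end of $S$, that is, the end which takes positive values on $P\setminus\{1\}$. The part of $Q$ in this block is the sum of the pairwise non-isomorphic indecomposable modules $Q_S=P_S\otimes P_\psi^*$.

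Root the tree at its exceptional vertex. If there is none, use a vertex fixed by the stabilizer of the block in $\Gamma\times{\rm Gal}(\overline\QQ_\ell/\QQ_\ell)$. Such a vertex exists, since this group reverses no edge. Make these choices compatibly for conjugate blocks. Let $Q'$ be the sum of the $Q_S$ for which the positive end of $S$ is the nearer to the root. This set of edges is invariant, so $Q'$ may be taken to be an $\mathcal O\Theta$-summand of $Q$, and $\mu=[M]-[Q']$ has values in $\QQ_\ell$.

Since the character of $P_S$ is the sum of the two ends of $S$, the virtual bimodule $\mu$ sends $\psi$ to plus or minus the end of $S$ farther from the root. So it is an isometry on the span of the $\psi$. A complement to this span consists of the class functions which vanish on $\ell$-regular elements. On these $\mu$ agrees with $M$, and it preserves their inner products with all class functions, because $M$ is a stable equivalence. So $\mu$ is an isometry. Corresponding cyclic blocks have equally many characters, and Lemma \ref{Criterion} applies.
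\end{proof}

For the alternating groups themselves, the conjecture was proved by Brunat and Nath \cite{BN}. We need the inductive condition, including the spin characters.

\begin{lemma} \label{Alt}
The inductive condition holds for $X=2.A_n$ if $\ell\geq5$ and $n\geq2\ell$.
\end{lemma}
\begin{proof}
Write $n=r+\ell w$ with $0\leq r<\ell$. Let $\hat X$ be the double cover of $S_n$ in which transpositions lift to involutions. Let $\hat N$ be the preimage of $S_r\times(S_\ell\wr S_w)$, which contains the normalizer of a Sylow subgroup $P$, and let $N=\hat N\cap X$. We grade $\QQ_\ell\hat X$ and $\QQ_\ell\hat N$ by the sign.

A graded central simple algebra $B$ has an element $J$, unique up to a scalar, which is either odd and central, or even and induces the grading by conjugation. The \emph{invariant} of $B$ is the parity of $J$ together with the square class of $J^2$. These invariants form a group under the graded tensor product \cite{Wa64}. Suppose that components $B$ of $\QQ_\ell\hat X$ and $B'$ of $\QQ_\ell\hat N$ have the same invariant and lie over the same character of $Z(X)$. Then the center $\QQ_\ell[J\otimes J']$ of the even part of $B\otimes B'^{\rm op}$ is split. Either factor gives a $\QQ_\ell$-valued character of $\Theta$, which matches the one or two characters of $X$ in $B$ with those of $N$ in $B'$. By Lemma \ref{Criterion}, it is enough to match the components of $\ell'$-degree so as to preserve these data. We do so by taking the core and quotient of a partition, and the bar core and bar quotient of a strict partition. By the hook and bar formulas \cite{Ol93}, this matches the components of $\ell'$-degree. It remains to compare invariants.

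Consider first the characters of $S_n$ and of $S_r\times(S_\ell\wr S_w)$. They are all afforded over $\QQ$, and the matching commutes with multiplication by the sign. So we need only consider a self-conjugate partition $\lambda$. By Frobenius's formula, $J^2$ is then $\delta(\lambda)=\prod h^*$, where $h$ runs over the diagonal hook lengths and $h^*=(-1)^{(h-1)/2}h$. Let $\kappa$ be the core, let $\nu$ be the middle component of the quotient, and let $2j=w-|\nu|$. The $h$ divisible by $\ell$ are $\ell$ times the diagonal hook lengths of $\nu$. The others reduce to those of $\kappa$ in $j$ steps, each of which lowers one by $2\ell$ or deletes two with sum $2\ell$. Each step multiplies the square class by $-1$. So in $\QQ_\ell^\times/\QQ_\ell^{\times2}$ we have
$$\delta(\lambda)=\delta(\kappa)\cdot(\ell^*)^{|\nu|}\delta(\nu)\cdot(-1)^j.$$
The local character is induced from a product of smaller wreath products. Its $J$ is the product of those for $\kappa$, for $\nu$, and for $|\nu|$ copies of the middle hook character of $S_\ell$, with the intertwiner given by an involution of sign $(-1)^j$ which exchanges the other components in conjugate pairs. The square of this intertwiner is that sign. So the invariants agree.

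For the spin characters, let $\langle c\rangle$ be the graded algebra $\QQ_\ell[x]/(x^2-c)$, with $x$ odd, and also its invariant. Thus $\langle c\rangle\langle-c\rangle=1$. For a subgroup $S\leq S_n$, Sergeev's isomorphism \cite[Ch. 13]{Kl05} identifies $\langle-2\rangle^{\otimes n}\rtimes S$ with the graded tensor product of $\langle-2\rangle^{\otimes n}$ and the spin group algebra of $S$. It is defined over $\QQ$, the spin generators being $s_i(x_i-x_{i+1})/2$. So we may compare these crossed products instead. By Schur's formula for the spin character values on the class $\lambda$ \cite{Sc11}, the component of $\langle c\rangle\wr S_n$ attached to a strict partition $\lambda$ has invariant
\begin{equation} \label{spin}
\textstyle\prod_i\langle c\lambda_i\rangle
\end{equation}
when $c=-2$. The formula follows for all $c$, since rescaling $c$ rescales $J^2$ by the same factor if $J$ is odd, and does not change it if $J$ is even.

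Take $c=-2$. The components of $\langle c\rangle\wr S_\ell$ of $\ell'$-degree belong to $(\ell)$, with invariant $\langle c\ell\rangle$, and to the partitions $(\ell-i,i)$, with trivial invariant. Each is $B_0\otimes B'$, where $B_0$ has trivial invariant and $B'$ is $\langle c\ell\rangle$ or $\QQ_\ell$. The group $S_j$ acts on $B_0^{\otimes j}$ through a homomorphism to its even units, so $(B_0\otimes B')\wr S_j\cong B_0^{\otimes j}\otimes(B'\wr S_j)$. Let $\lambda$ have bar core $\kappa$, and let the $\ell\nu_i$ be its parts divisible by $\ell$. By \eqref{spin}, the matching local component has invariant $\prod\langle c\kappa_i\rangle\prod\langle c\ell\nu_i\rangle$. The other parts of $\lambda$ reduce to $\kappa$ by lowering a part by $\ell$ or deleting two parts with sum $\ell$. Neither operation changes \eqref{spin}, so the invariants agree again.
\end{proof}

\begin{thm} \label{MainThm}
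Let $\ell\geq11$ be a prime, and let $G$ be a finite group with Sylow $\ell$-subgroup $P$. Then there is an $\cH$-equivariant bijection $\Irr_{\ell'}(G)\to\Irr_{\ell'}(N_G(P))$.
\end{thm}
\begin{proof}
We check the inductive condition, using the classification of finite simple groups. It holds for groups of Lie type in characteristic $\ell$ by \cite{Ru21,Jo1}, and for the Suzuki and Ree groups by \cite{Jo2}. It holds for the alternating groups by Lemmas \ref{Cyclic} and \ref{Alt}. Theorem \ref{LieThm} covers the other groups of Lie type, except for the Tits group and the groups with an exceptional multiplier.

For these exceptions and for the sporadic groups, $\Out(X)$ is a $\{2,3\}$-group. Also $|P|=\ell$, unless $(X,\ell)$ is $(J_4,11)$, $(M,11)$ or $(M,13)$ \cite{Atlas}. So Lemma \ref{Cyclic} leaves only these three cases. In them the multiplier and $\Out(X)$ are trivial, and by Lemma \ref{Criterion} we need only an $\cH$-equivariant bijection with $N=N_X(P)$. Navarro \cite{Na04} checked for the sporadic groups that each element of $\cH$ fixes equally many characters on the two sides. The three normalizers are $11^{1+2}{:}(5\times2S_4)$, $11^2{:}(5\times2A_5)$ and $13^{1+2}{:}(3\times4S_4)$. In each, the center of the complement induces all scalars on $P/P'$. So the local characters are $\ell$-rational, and $\cH$ acts on them through a cyclic quotient. For such an action the permutation character determines the $\cH$-set, and the bijection exists.
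\end{proof}

\noindent{\bf Remarks.} The isomorphism of Theorem \ref{EndThm} also shows that $\psi$ and $\chi_\psi$ have the same Schur index over $\QQ_\ell$, for every $\psi\in\Irr(N)$.

For $\ell=5$ and $\ell=7$, the argument above reduces the conjecture to finitely many groups. These are the sporadic groups, the Tits group, and the groups of Lie type with an exceptional multiplier, whose order is divisible by $\ell^2$. We have not checked them. We do not treat $\ell=3$.

\end{document}
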